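\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\numberwithin{equation}{section}

\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\curv}{\mathrm{curv}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\spn}{\mathrm{span}}

\begin{document}
\title[Removing Flats from Products of Spheres]{Some Principles for Removing
Flats, and Positive Curvature on $S^5\times S^5$ and $S^6\times S^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

No obstruction is known to prevent a closed, simply connected, nonnegatively
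curved manifold from carrying a metric of positive sectional curvature.
Products of spheres are the first test of whether there is one. Their zero
curvature planes are tangent to totally geodesic flat tori, and by Strake
\cite{St} such a torus rules out deformations that are positive to first
order.

Petersen and Wilhelm \cite{PW} proposed using the rigidity of flats as a tool.
They gave conditions under which a deformation keeps the curvature nonnegative
along a family of flats \cite[Theorem 2.4]{PW}. They also gave conditions under
which fiber scaling makes the curvature of a flat integrally positive
\cite[Theorem 4.1]{PW}, and then made it pointwise positive on the tangent
planes of a single torus. As they stress, this does not control the nearby
planes.

Since then Brendle and Hung \cite{BH} have put positive curvature on
$S^2\times S^2$. Guo, Fang and Lu did so for $S^2\times S^3$ and
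$S^3\times S^3$ \cite{GFL1,GFL2}, Li and Petersen for $S^7\times S^7$
\cite{LP}, and Ottenburger for circle bundles over $S^2\times S^2$ \cite{Ot}.
The Gromoll--Meyer sphere, which motivated \cite{PW}, is treated in
\cite{Ou,GFL3}. To our knowledge these are the only products of spheres known
to have positive curvature.

In this paper we give principles that make \emph{all} planes near an entire
family of flats positively curved, and we use them to prove the following.

\begin{main}\label{A}
The manifolds $S^5\times S^5$ and $S^6\times S^6$ admit metrics of positive
sectional curvature.
\end{main}

In particular there is a positively curved $10$--manifold with Euler
characteristic zero. One of the two families of flats that we meet can be
removed in every dimension.

\begin{main}\label{B}
For every $n\geq2$ there are nonnegatively curved metrics on $S^n\times S^n$,
arbitrarily $C^\infty$--close to the round product, whose curvature is positive
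at every point $(p,q)$ with $\ip{p,q}\neq0$.
\end{main}

Thus every $S^n\times S^n$ is almost positively curved in the sense of Wilking
\cite{Wi}. Our construction also answers a question about analytic deformations
that goes back to \cite{BDS}. Burago and Qiu \cite{BQ} approximate the round
$S^2\times S^2$ by a sequence of positively curved metrics, and leave the
following open.

\begin{main}\label{C}
There is a real analytic family of metrics $g_\tau$ on $S^2\times S^2$ such
that $g_0$ is the round product and $g_\tau$ has positive sectional curvature
for all small $\tau>0$.
\end{main}

The statement one would most like is that $S^n\times S^n$ has positive
curvature for all $n\geq 2$. We do not prove this. Theorem \ref{reduction}
gives a sufficient condition in terms of a cubic polynomial on symmetric
endomorphisms of $\mathfrak{so}(n+1)$, but we have not been able to satisfy it
for $n=4$ or $n\geq8$.

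After the diagonal Cheeger deformation, the flats of $S^n\times S^n$ are
products of two great circles that either coincide or are orthogonal. The
further metric changes that we use are
\begin{itemize}
\item a \emph{twist} of each factor by the other, which gives positive
curvature to second order near all flats of the first kind except one,
\item a \emph{drift}, which moves the flats so that curvature can be
transported to places where there is none, and
\item a change in the second fundamental form of the \emph{hypersurface}
$\ip{p,q}=0$, which contains all flats of the second kind.
\end{itemize}

Section 2 contains the abstract second order criterion, and Section 3 describes
the flats. The twist and the drift are the subject of Sections 4 and 5, where
we also prove Theorems \ref{B} and \ref{C}. Section 6 treats the hypersurface.
In Section 7 we combine the three changes and prove Theorem \ref{A}.

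Several of these ideas have precedents. Minimizing transversally to the zero
planes comes from \cite{BH}. The two families of flats, and the use of a
separate tensor for the second family, appear in \cite{GFL2,LP}. Stretching the
factors by height functions is used in \cite{LP}, and our argument for $n=6$ is
a $G_2$ analogue of the use of $\mathrm{Spin}(7)$ there. Flats along which the
great circle moves are used for $S^2\times S^2$ in \cite{SV}. The cubic
polynomial is a relative of the third derivative studied by Huizenga and Tapp
\cite{HT}. The new features are a treatment of the first family that works for
all $n$ and can leave the second family intact, the reduction in Theorem
\ref{reduction}, and the averaging argument for $n=5$. Our proofs do not rely
on the recent preprints.

\section{Deformations Near Families of Flats}

Let $M$ be closed. A \emph{form} will mean a smooth function on $T^*M$ that is
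quadratic on each fiber; we identify it with the corresponding symmetric
bilinear form. We describe a metric by its cometric, the form
$H(\alpha)=|\alpha|^2$. Closeness and continuity of forms refer to the
$C^\infty$--topology.

Let $\mathcal G$ be the bundle of $2$--planes in $T^*M$. For
$\Pi\in\mathcal G$ we write $\sec_H(\Pi)$ for the curvature of the dual plane,
and we set $\curv(X,Y)=R(X,Y,Y,X)$. A dot denotes differentiation along the
geodesic flow. If $\ell$ is a function on $T^*M$ that is linear on the fibers,
then $\dot\ell$ is a form, and it is the Lie derivative of $H$ along a vector
field.

A \emph{flat} is a totally geodesic isometric immersion $S$ of a Euclidean
plane. We let $S^\flat\subset T^*M$ be the set of covectors dual to its tangent
vectors, and we call the fibers of $S^\flat$ the \emph{planes of $S$}. A form
$m$ \emph{vanishes to second order} on a subset of $T^*M$ if $m$ and $dm$
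vanish there.

\begin{lemma}\label{flat}
Let $\Pi$ be a plane of a flat $S$ of $H$. Let $\alpha,\beta$ be dual to the
coordinate fields $\partial_1,\partial_2$ of linear coordinates on $S$.
\begin{enumerate}
\item The function $\sec_H$ and its differential vanish at $\Pi$.
\item The first variation $L(h)=\frac{d}{ds}\big|_0\sec_{H+sh}(\Pi)$ is
\begin{equation}\label{L}
L(h)=\frac{\partial_2^2h(\alpha,\alpha)-2\partial_1\partial_2h(\alpha,\beta)
+\partial_1^2h(\beta,\beta)}{2|\alpha\wedge\beta|^2}.
\end{equation}
Moreover $L(\dot\ell)=0$ for every fiberwise linear $\ell$.
\item If $m$ vanishes to second order on $S^\flat$ and $H+m$ is a cometric,
then $S$ is a flat of $H+m$, with the same fields $\alpha,\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Gauss and Codazzi equations, $R(X,Y)Z=0$ for $X,Y,Z$ tangent to $S$. So
tilting $\Pi$ does not change its curvature to first order. The second Bianchi
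identity expresses $(\nabla_eR)(X,Y,Y,X)$ through derivatives along $S$ of
these vanishing components. This proves (1); compare \cite[Lemma 3.1]{LP}.

By (1) we may compute $L(h)$ on the fixed tangent plane of $S$. The second
fundamental form of $S$ is $O(s)$, so $L(h)$ is the first variation of the
intrinsic curvature. The coefficients of the induced metric vary by
$-h(\alpha,\alpha)$, $-h(\alpha,\beta)$ and $-h(\beta,\beta)$, which gives
\eqref{L}. Also $L(\dot\ell)$ is a derivative of $\sec_H$ at $\Pi$, so it
vanishes by (1).

In (3) the two geodesic flows have the same generator along the invariant set
$S^\flat$. So straight lines in $S$ remain geodesics, with the same covectors.
Thus $\nabla_{\partial_i}\partial_j=0$ for the new metric.
\end{proof}

A compact submanifold $Z\subset\mathcal G$ is a \emph{flat locus} if each
$\Pi\in Z$ is a plane of a flat whose planes all lie in $Z$. It is
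\emph{nondegenerate} if the Hessian of $\sec_H$ is positive definite on its
normal bundle. This is the quadratic nondegeneracy condition of \cite{PW}, with
motion of the base point included. Lemma \ref{flat}(1) and Taylor's formula
give the following counterpart of \cite[Theorem 2.4]{PW}.

\begin{lemma}\label{stable}
Let $Z$ be a nondegenerate flat locus of $H$. There is a neighborhood
$\mathcal U$ of $Z$ with the following property. If $H'$ is sufficiently close
to $H$ and has $Z$ as a flat locus, then $Z$ is nondegenerate for $H'$, and
$\sec_{H'}>0$ on $\mathcal U\setminus Z$.
\end{lemma}

Now let $Z$ be a nondegenerate flat locus. Call $h$ \emph{admissible} if
$L(h)=0$ on $Z$. For such an $h$, any form $k$, and $\Pi\in Z$, the function
$\sec_{H+sh+s^2k}$ on $\mathcal G\times\mathbb R$ vanishes to second order at
$(\Pi,0)$. Let $q_\Pi(v,s)$ be its quadratic Taylor polynomial, and set
\[
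Q(h,k)(\Pi)=\min_{v\in T_\Pi\mathcal G}q_\Pi(v,1).
\]
Equivalently, $Q(h,k)(\Pi)$ is the least value of
$\lim s^{-2}\sec_{H+sh+s^2k}(\Pi_s)$ over smooth curves with $\Pi_0=\Pi$.

The polynomial $q_\Pi$ depends only on the class of $v$ modulo $T_\Pi Z$. So
the minimum may be taken over any complement of $T_\Pi Z$, and on such a
complement it is a nondegenerate minimum. It follows that $Q$ is continuous on
$Z$. It also depends continuously on $(H,h,k)$, as long as $Z$ remains a flat
locus and $h$ remains admissible.

\begin{theorem}\label{criterion}
Let $Z$ be a nondegenerate flat locus and let $h$ be admissible.
\begin{enumerate}
\item If $Q(h,k)>0$ on $Z$, then $Z$ has a neighborhood on which
$\sec_{H+sh+s^2k}>0$ for all small $s\neq0$.
\item $Q(h,k+k')=Q(h,k)+L(k')$.
\item If $m$ is admissible and vanishes to second order on $S^\flat$, where $S$
is a flat with planes in $Z$, then $Q(h+m,k)=Q(h,k)$ at the planes of $S$.
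\end{enumerate}
\end{theorem}

\begin{proof}
In tubular coordinates $(\Pi,v)$ about $Z$ the curvature is
$q_\Pi(v,s)+O((|v|+|s|)^3)$. If $Q>0$, then $q_\Pi$ is positive definite in
$(v,s)$, uniformly in $\Pi$. This proves (1). Part (2) is immediate.

For (3), consider the curvature of $H+sh+s^2k+\sigma m$, and let $\Pi$ be a
plane of $S$. By Lemma \ref{flat}, its value, its differential on $\mathcal G$,
and its $s$--derivative all vanish at $(\Pi,s=0)$ for every small $\sigma$. So
$\sigma$ does not occur in the Taylor polynomial of order two. Now put
$\sigma=s$.
\end{proof}

\section{Cheeger Deformations of $S^n\times S^n$}

From now on $M=S^n\times S^n$ with $n\geq2$, and $G=SO(n+1)$ acts diagonally.
We identify $\fg$ with $\Lambda^2\mathbb R^{n+1}$ by
\[
(v\wedge w)z=\ip{v,z}w-\ip{w,z}v,\qquad \ip{A,v\wedge w}=\ip{Av,w}.
\]
A covector at $(p,q)$ is a pair $(x,y)$ with $x\perp p$ and $y\perp q$. Its
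momenta are
\[
\xi=p\wedge x,\qquad\eta=q\wedge y,\qquad\mu=\xi+\eta.
\]
Fix $t>0$. For a small symmetric endomorphism $\Psi$ of $\fg$, set
\[
H_\Psi=|x|^2+|y|^2+t|\mu|^2+\ip{\Psi\mu,\mu}.
\]
Thus $H_0$ is the diagonal Cheeger deformation of the round product. With
$U=(t+\Psi)\mu$, the geodesic flow of $H_\Psi$ is
\begin{equation}\label{flow}
\dot p=x+Up,\quad \dot x=-|x|^2p+Ux,\quad
\dot q=y+Uq,\quad \dot y=-|y|^2q+Uy.
\end{equation}

We say that $\Psi$ has \emph{Cheeger type} if
\[
\Psi\mu=\varepsilon\big(\mu_\fk+\ip{\mu,K}K\big),\qquad\varepsilon\geq0.
\]
Here $\mu_\fk$ is the projection to the Lie algebra $\fk$ of a closed subgroup,
and either $K\in\fk$, or $\fk=0$ and $K\in\fg$ is arbitrary. Then $H_\Psi$
comes from successive Cheeger deformations \cite{Ch} by $G$, by the subgroup,
and by the flow of $K$. By O'Neill's formula, the vectors dual to $(x,y)$ and
$(x',y')$ satisfy
\begin{equation}\label{cheeger}
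\curv\geq|x\wedge x'|^2+|y\wedge y'|^2+\frac{t^3}4|[\mu,\mu']|^2
+\frac{\varepsilon^3}4|[\mu_\fk,\mu'_\fk]|^2.
\end{equation}

The first two terms vanish exactly on the \emph{split} planes
$\Pi=\spn\{(x,0),(0,y)\}$. For a split plane we always take $|x|=|y|=1$, and we
write
\[
\xi=p\wedge x,\quad\eta=q\wedge y,\quad P=\spn\{p,x\},\quad P'=\spn\{q,y\}.
\]
If $[\xi,\eta]=0$, then the projections $-\xi^2$ and $-\eta^2$ commute, and
$P\cap P'$ is $\xi$--invariant. So $P=P'$ or $P\perp P'$. This gives two
disjoint compact submanifolds of $\mathcal G$,
\[
Z_1=\{P=P'\},\qquad Z_2=\{P\perp P'\}.
\]
On $Z_1$ we choose the signs so that $\xi=\eta$, and we call this bivector
$\zeta$. The planes of $Z_2$ lie over the hypersurface
\[
\Sigma=\{\ip{p,q}=0\}.
\]
When $n=2$ the set $Z_2$ is empty.

\begin{lemma}\label{flats}
In each of the following cases $\Pi$ is a plane of a flat of $H_\Psi$, with
linear coordinates $\tau_1,\tau_2$ and dual fields $\alpha,\beta$.
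\begin{enumerate}
\item $\Pi\in Z_1$ and $\Psi$ is arbitrary. The planes of the flat lie in
$Z_1$. The momenta $(\xi,\eta)$ of $\alpha$ and $\beta$ are $(\zeta,0)$ and
$(0,\zeta)$, where $\partial_1\zeta=\partial_2\zeta=[\Psi\zeta,\zeta]$.
\item $\Pi\in Z_2$, $\Psi$ has Cheeger type, and $[\xi_\fk,\eta_\fk]=0$. The
planes of the flat lie in $Z_2$. The momenta of $\alpha$ and $\beta$ are
$(\Ad_u\xi,0)$ and $(0,\Ad_u\eta)$, where
\[
u=\exp(\varepsilon\ip{\theta,K}K)\exp(\varepsilon\theta_\fk),\qquad
\theta=\tau_1\xi+\tau_2\eta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $g:\mathbb R^2\to G$ satisfies $g(0)=1$ and
\[
(\partial_1g)g^{-1}=(t+\Psi)\Ad_g\xi,\qquad
(\partial_2g)g^{-1}=(t+\Psi)\Ad_g\eta.
\]
Put
\[
S=g\cdot(e^{\tau_1\xi}p,e^{\tau_2\eta}q),\qquad
\alpha=g\cdot(e^{\tau_1\xi}x,0),\qquad\beta=g\cdot(0,e^{\tau_2\eta}y).
\]
Then $c_1\alpha+c_2\beta$ solves \eqref{flow} along every line with direction
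$(c_1,c_2)$. Hence $\nabla_{\partial_i}\partial_j=0$, and $S$ is a flat.

In case (1) the two equations for $g$ coincide, and we solve them by a function
of $\tau_1+\tau_2$. In case (2) we take $g=u\exp(t\theta)$. This is a solution
because $[\xi,\eta]=[\xi_\fk,\eta_\fk]=0$, and because $\Ad_u$ commutes with
the projection to $\fk$.
\end{proof}

\begin{proposition}\label{background}
The cometric $H_0$ is nonnegatively curved. Its zero planes are $Z_1\cup Z_2$,
and both $Z_1$ and $Z_2$ are nondegenerate flat loci.
\end{proposition}

\begin{proof}
Only nondegeneracy remains to be shown. Let $v$ be in the kernel of the Hessian
at a point of $Z_i$. By \eqref{cheeger}, the derivatives along $v$ of
$x\wedge x'$, $y\wedge y'$ and $[\mu,\mu']$ vanish. The first two conditions
say that $v$ is tangent to the manifold of split planes.

After subtracting an infinitesimal rotation, we may assume that $v$ fixes
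$\xi$. The variation of $\eta$ lies in $P'\wedge P'^\perp$ and is annihilated
by $\ad_\xi$. If $P=P'$, then $\ad_\xi$ is injective on this space. If
$P\perp P'$, its kernel is $P'\wedge(P+P')^\perp$. In both cases $v$ is tangent
to $Z_i$.
\end{proof}

\section{Twisting Principle}

Fix orthonormal vectors $a,b\in\mathbb R^{n+1}$. For any cometric $H$ on $M$,
define
\[
h_H=\big(\ip{a,x}+\ip{b,y}\big)^{\displaystyle\cdot}
+t\ip{p\wedge a-q\wedge b,[\xi,\eta]},
\]
where the dot refers to the geodesic flow of $H$. The bracket $[\xi,\eta]$
vanishes on every covector in a plane of $Z_1$. So by Lemma \ref{flat}(2),
\emph{$h_H$ is admissible on $Z_1$ whenever $Z_1$ is a flat locus of $H$.}

Using \eqref{flow} and the identity
\begin{equation}\label{bracket}
[p\wedge a,\xi]=a\wedge x-\ip{a,p}\xi,
\end{equation}
we find that
\begin{equation}\label{stretch}
h_{H_0}=-\ip{a,p}\big(|x|^2+t\ip{\xi,\mu}\big)
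-\ip{b,q}\big(|y|^2+t\ip{\eta,\mu}\big).
\end{equation}
For a plane of $Z_1$, let $a^\perp$ and $b^\perp$ denote the components
orthogonal to $P$.

\begin{theorem}\label{twist}
For the cometric $H_0$ there is a form $k$ such that
\[
Q(h_{H_0},k)\geq\frac{t^2}{16(1+2t)}\big(|a^\perp|^2+|b^\perp|^2\big)
\quad\text{on }Z_1.
\]
The form $k$ is a polynomial in $(p,q,x,y)$ whose degree is bounded
independently of $t$.
\end{theorem}

\begin{proof}
We build the deformation on $G\times M$, with the projection
$(g,p,q)\mapsto(g^{-1}p,g^{-1}q)$. Put $\bar a=ga$ and $\bar b=gb$, and define
the $\fg$--valued $1$--forms
\[
A=p\wedge\big(\ip{\bar a,p}dp-d\bar a\big),\qquad
B=q\wedge\big(\ip{\bar b,q}dq-d\bar b\big).
\]
For small $s$,
\[
\hat g_s=t^{-1}|dg\,g^{-1}|^2+|dp+sBp|^2+|dq+sAq|^2
\]
is a metric that is invariant under the diagonal left action of $G$. Let
$\mathcal H_s$ be the quotient cometric. Then $\mathcal H_0=H_0$, and at $g=1$
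the vector dual to $(x,y)$ has $\hat g_0$--horizontal lift $(-t\mu,x,y)$.

\smallskip\noindent\emph{The first order term.}
With $\hat\xi=p\wedge dp$ and $\hat\eta=q\wedge dq$, the derivative of
$\hat g_s$ at $s=0$ is
\[
\hat h(v,v)=2\ip{A(v),\hat\eta(v)}+2\ip{B(v),\hat\xi(v)}.
\]
The derivative of $\mathcal H_s$ is $-\hat h(v,v)$ with $v=(-t\mu,x,y)$. For
$\ell=\ip{p\wedge a,\eta}$, \eqref{flow} gives
$\dot\ell=\ip{x\wedge a-p\wedge t\mu a,\eta}$. So by \eqref{bracket},
\[
-\ip{A(v),\hat\eta(v)}=-\ip{p\wedge(\ip{a,p}x+t\mu a),\eta}
=\dot\ell+\ip{p\wedge a,[\xi,\eta]}.
\]
The other term is symmetric. Hence the first order term of $\mathcal H_{ts/2}$
is admissible, and it differs from $h_{H_0}$ by a Lie derivative along a
polynomial vector field.

Pulling back by the flow of this field gives a family
$H_0+sh_{H_0}+s^2k+O(s^3)$, with $k$ a polynomial of bounded degree. The pull
back does not change $Q$. It therefore suffices to show that the family
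$\mathcal H_s$ has
\begin{equation}\label{goal}
Q\geq\frac{|a^\perp|^2+|b^\perp|^2}{4(1+2t)}.
\end{equation}

\smallskip\noindent\emph{A flat of dimension three.}
Fix $\Pi\in Z_1$ and consider
\[
F(\tau_0,\tau_1,\tau_2)=(e^{\tau_0\zeta},e^{\tau_1\zeta}p,e^{\tau_2\zeta}q).
\]
This is flat and totally geodesic for $\hat g_0$. Along $F$ we have
$p\wedge\zeta\bar a=\ip{\bar a,p}\zeta$, so $A=\omega_a\zeta$ and
$B=\omega_b\zeta$, where
\[
\omega_a=\ip{\bar a,p}\,d(\tau_1-\tau_0),\qquad
\omega_b=\ip{\bar b,q}\,d(\tau_2-\tau_0).
\]
These $1$--forms are closed, since $\ip{\bar a,p}$ depends only on
$\tau_1-\tau_0$, and similarly for $\ip{\bar b,q}$. So the metric that
$\hat g_s$ induces on $F$,
\[
t^{-1}d\tau_0^2+(d\tau_1+s\omega_b)^2+(d\tau_2+s\omega_a)^2,
\]
is flat for all small $s$.

Let $v$ be tangent and $e$ normal to $F$. The first variation of
$\ip{\II(v,v),e}$ is $(\nabla_v\hat h)(v,e)-\frac12(\nabla_e\hat h)(v,v)$. The
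components of $\hat\eta$ are Killing forms, so the first summand of $\hat h$
contributes
\[
\ip{dA(v,e),\hat\eta(v)}+\ip{(\nabla_vA)(v),\hat\eta(e)}
+\ip{A(v),d\hat\eta(v,e)}.
\]
The last two terms vanish, because $A(v)$ and $(\nabla_vA)(v)$ are multiples of
$\zeta$, and $dq(e)\perp P$. For the first term we have
$\hat\eta(v)=d\tau_2(v)\zeta$. Since $dp(e)\perp P$ and
$dp(v)=d\tau_1(v)\zeta p$, we also have
\[
\ip{dA(v,e),\zeta}
=d\tau_1(v)\big(\ip{p,d\bar a(e)}-d\ip{\bar a,p}(e)\big)
=-\ip{\bar a,dp(e)}\,d\tau_1(v).
\]
Adding the symmetric contribution of $B$ gives
\[
\II_s(v,v)=-s\,d\tau_1(v)\,d\tau_2(v)\,\nu+O(s^2),\qquad
\nu=(0,a^\perp,b^\perp).
\]
The leading term is parallel along $F$. By the Gauss and Codazzi equations,
every component of the curvature tensor of $\hat g_s$ with three arguments
tangent to $F$ is $O(s^2)$. Moreover, for $v,w$ tangent to $F$,
\[
\curv_{\hat g_s}(v,w)=\frac{s^2}4|\nu|^2(d\tau_1\wedge d\tau_2)(v,w)^2+O(s^3).
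\]

\smallskip\noindent\emph{Nearby planes.}
The horizontal lift of $\Pi$ is spanned by $v=(-t\zeta,x,0)$ and
$w=(-t\zeta,0,y)$. These satisfy $(d\tau_1\wedge d\tau_2)(v,w)=1$ and
$|v\wedge w|^2=1+2t$.

Let $\Pi_s$ be a smooth curve through $\Pi$ in the fiber of $\mathcal G$ over
$(p,q)$. Its $\hat g_s$--horizontal lift is spanned by vectors $v+sv_1$ and
$w+sw_1$. Expand their curvature multilinearly. The terms that are linear in
$(v_1,w_1)$ are $O(s^3)$. The sum of the remaining terms that involve
$(v_1,w_1)$ is $\curv_{\hat g_0}(v+sv_1,w+sw_1)+O(s^3)$, and $\hat g_0$ is
nonnegatively curved. So by O'Neill's formula,
\[
\lim_{s\to0}s^{-2}\sec_{\mathcal H_s}(\Pi_s)\geq\frac{|\nu|^2}{4(1+2t)}.
\]
Over the set where $q\neq\pm p$, the manifold $Z_1$ is the image of a smooth
section of $\mathcal G$. There the fiber is complementary to $Z_1$, and
\eqref{goal} follows. These planes are dense in $Z_1$ and $Q$ is continuous, so
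\eqref{goal} holds everywhere.
\end{proof}

\section{Drift Principle}

The bound in Theorem \ref{twist} vanishes only when $\zeta=\pm\zeta_0$, where
$\zeta_0=a\wedge b$. For $H_0$ these planes form a closed torus, so no first
variation can be positive on all of them. A small $\Psi$ changes this, since
$\zeta$ then moves along the flats.

We call a covector \emph{of the first kind} if it lies in a plane of $Z_1$.

\begin{theorem}\label{drift}
Suppose that $C=[\Psi\zeta_0,\zeta_0]\neq0$. Consider continuous families
\[
H^\varepsilon=H_{\varepsilon\Psi}+m_\varepsilon\quad\text{and}\quad
h_\varepsilon,\qquad\varepsilon\geq0,
\]
where $m_0=0$, each $m_\varepsilon$ vanishes to second order on the covectors
of the first kind, and $h_\varepsilon$ is admissible on $Z_1$ for
$H^\varepsilon$. Assume that for some form $k$ and some $c>0$,
\[
Q(h_0,k)\geq c\big(|a^\perp|^2+|b^\perp|^2\big)\quad\text{on }Z_1.
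\]
Then there is a $\lambda>0$ such that, for all small $\varepsilon>0$, the
cometric $H^\varepsilon$ has
\[
Q\big(h_\varepsilon,\,k+\lambda\varepsilon^{-2}\ip{\xi,C}^2\big)>0
\quad\text{on }Z_1.
\]
\end{theorem}

\begin{proof}
By Lemmas \ref{flat}(3), \ref{stable} and \ref{flats}(1), $Z_1$ is a
nondegenerate flat locus of $H^\varepsilon$. On its flats the form
$k_1=\ip{\xi,C}^2$ has $k_1(\alpha,\alpha)=\ip{\zeta,C}^2$ and
$k_1(\alpha,\beta)=k_1(\beta,\beta)=0$. Since
$\partial_2\zeta=\varepsilon[\Psi\zeta,\zeta]$, formula \eqref{L} gives
\[
L(k_1)=\frac{\varepsilon^2\rho(\zeta)}{|\alpha\wedge\beta|^2}.
\]
Here $2\rho$ is the second derivative of $\ip{\zeta,C}^2$ along the vector
field $\zeta\mapsto[\Psi\zeta,\zeta]$. It does not depend on $\varepsilon$.
Since $\ip{\zeta_0,C}=0$, we have $\rho(\pm\zeta_0)=|C|^4>0$.

By Theorem \ref{criterion}(2), the function in the conclusion is
\[
Q(h_\varepsilon,k)+\frac{\lambda\rho(\zeta)}{|\alpha\wedge\beta|^2}.
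\]
This expression is continuous up to $\varepsilon=0$. At $\varepsilon=0$ the
first term is nonnegative, and $\rho>0$ wherever the first term vanishes. By
compactness the sum is positive on $Z_1$ for some small $\lambda>0$. For this
$\lambda$ it stays positive when $\varepsilon$ is small.
\end{proof}

For the two proofs that follow, choose a unit vector $a'\perp a,b$, and put
\[
K=a\wedge(b+a'),\qquad\Psi\mu=\ip{\mu,K}K,\qquad
H^\varepsilon=H_{\varepsilon\Psi}.
\]
Then $[\Psi\zeta_0,\zeta_0]\neq0$. For small $\varepsilon\geq0$, Lemmas
\ref{stable} and \ref{flats} show that $Z_1$ and $Z_2$ are nondegenerate flat
loci of $H^\varepsilon$, and that all other planes are positively curved.

\begin{proof}[Proof of Theorem \ref{B}]
We arrange that the deformation does not disturb $Z_2$. Where $q\neq\pm p$,
split $T^*M=\mathcal T\oplus\mathcal O$. Here $\mathcal T$ consists of the
covectors with $x,y\in\spn\{p,q\}$, and $\mathcal O$ consists of those with
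$x,y\perp\spn\{p,q\}$. On this set the covectors of the first kind are exactly
$\mathcal T$, and the planes of $Z_2$ lie in $\mathcal O|_\Sigma$.

Let $\chi$ be a function that equals $1$ near $\Sigma$ and is supported where
$q\neq\pm p$. For a form $f$ with blocks $f_{\mathcal{TT}}$,
$f_{\mathcal{TO}}$ and $f_{\mathcal{OO}}$, put
\[
\tilde f=f-\chi\,(f_{\mathcal{TO}}+f_{\mathcal{OO}}).
\]
Then $\tilde f$ vanishes to second order on $\mathcal O|_\Sigma$. It agrees
with $f$ on the covectors of the first kind, so $L(\tilde f)=L(f)$ on $Z_1$.

In particular $h_\varepsilon=\widetilde{h_{H^\varepsilon}}$ is admissible on
$Z_1$. By \eqref{stretch}, $h_{H_0}$ is invariant under the reflection that
fixes $\spn\{p,q\}$, so it has no $\mathcal{TO}$ block. Hence $h_0-h_{H_0}$
vanishes to second order on the covectors of the first kind. By Theorems
\ref{criterion}(3) and \ref{twist}, the hypotheses of Theorem \ref{drift} hold.

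For small $\varepsilon>0$ we thus obtain a form $k_\varepsilon$ with
$Q(h_\varepsilon,\tilde k_\varepsilon)=Q(h_\varepsilon,k_\varepsilon)>0$ on
$Z_1$. Consider
\[
H^\varepsilon+sh_\varepsilon+s^2\tilde k_\varepsilon
\]
for small $s>0$. It is positively curved on a fixed neighborhood of $Z_1$ by
Theorem \ref{criterion}(1). It has $Z_2$ as a flat locus by Lemma
\ref{flat}(3). So by Lemma \ref{stable} it is positively curved on a fixed
neighborhood of $Z_2$, except on $Z_2$ itself. The remaining planes are
positively curved by compactness.

The zero planes are therefore exactly $Z_2$, and these lie over $\Sigma$.
Choosing $t$, $\varepsilon$ and $s$ small, in that order, makes the metric as
close as we like to the round product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
When $n=2$ the set $Z_2$ is empty, so no cutoff is needed. Applying Theorem
\ref{drift} to $h_\varepsilon=h_{H^\varepsilon}$ gives positively curved
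cometrics that converge to the round product. They all lie in one finite
dimensional space $\mathcal V$ of forms that are polynomial in $(p,q,x,y)$.

By the Tarski--Seidenberg theorem, the positively curved cometrics in
$\mathcal V$ form a semialgebraic set. The curve selection lemma
\cite[Proposition 8.1.13]{BCR} says that any point in the closure of a
semialgebraic set is the value at $0$ of a real analytic curve that lies in the
set for small positive parameters. We apply this to the round product and take
the dual metrics.
\end{proof}

\section{Hypersurface Principle}

We now turn to $Z_2$, so let $n\geq3$. Let $T$ be any bilinear form on $\fg$.
With $\chi$ as above, and with $x^{\mathcal O},y^{\mathcal O}$ denoting the
components orthogonal to $\spn\{p,q\}$, put
\[
h_T=\chi\,\ip{p,q}\,T(p\wedge x^{\mathcal O},q\wedge y^{\mathcal O}).
\]
This form vanishes to second order on the covectors of the first kind. It also
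vanishes over $\Sigma$, so it is admissible on $Z_2$. It leaves the metric of
$\Sigma$ unchanged and changes its second fundamental form.

\begin{theorem}\label{hyper}
If $t>1$, there is a constant $c_t>0$ such that the cometric $H_0$ has
\[
Q(h_T,0)=c_t\,T(\xi,\eta)^2\quad\text{on }Z_2.
\]
\end{theorem}

\begin{proof}
Choose an orthonormal basis in which the given plane $\Pi$ has
$(p,x,q,y)=(e_1,e_2,e_3,e_4)$. Let $\Theta=e_1\wedge e_2\wedge e_3\wedge e_4$,
viewed as a $4$--form, and define the admissible form
\[
h=\ip{p,q}\,\Theta(p,x,q,y).
\]
Along the flat $S$ through $\Pi$, the bivectors $\xi$ and $\eta$ are constant.
So near $S^\flat$ the difference $h_T-T(\xi,\eta)h$ is the product of
$\ip{p,q}$ and another function that vanishes on $S^\flat$. By Theorem
\ref{criterion}(3), it suffices to show that $Q(h,0)(\Pi)>0$.

\smallskip\noindent\emph{Reduction by symmetry.}
For $D=\mathrm{diag}(d_1,\dots,d_{n+1})$ with $d_i=\pm1$, the map
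$(p,q)\mapsto(d_1Dp,d_3Dq)$ preserves $H_0$ and fixes $\Pi$. It multiplies $h$
by $d_2d_4$. So the differential of the first variation vanishes on every
isotypic component of $T_\Pi\mathcal G$ except the one with character $d_2d_4$.
The components are orthogonal for the Hessian, so the minimum that defines $Q$
is attained in this one component.

The vectors $(e_j,0)$ and $(0,e_j)$ have characters $d_1d_j$ and $d_3d_j$.
Hence no motion of the base point has character $d_2d_4$. The only tilts with
this character are that of $(e_2,0)$ toward $(e_4,0)$ and that of $(0,e_4)$
toward $(0,e_2)$. So we need only consider the planes at $(p,q)=(e_1,e_3)$ that
are spanned by
\[
X=(u,0),\qquad Y=(0,v),
\]
where $u,v$ are unit vectors in $\spn\{e_2,e_4\}$. By \eqref{flow}, the
covector $(u,0)$ is dual to $(1+t)X$, and similarly for $Y$. These vectors are
tangent to $\Sigma$. Put $r=\ip{u,v}$.

\smallskip\noindent\emph{The intrinsic curvature of $\Sigma$.}
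The hypersurface $\Sigma$ is a $G$--orbit. The action fields of $p\wedge u$ and
$q\wedge v$ are $X$ and $Y$, and they have squared length $1/(1+t)$. The action
field of $p\wedge q$ has squared length $2/(1+2t)$.

Thus $\Sigma$ is a Riemannian submersion over the Grassmannian of oriented
$2$--planes, whose symmetric metric is scaled by $1/(1+t)$. Since
$[p\wedge u,q\wedge v]=r\,p\wedge q$, O'Neill's formula gives
\[
\curv_\Sigma(X,Y)=\kappa r^2,\qquad
\kappa=\frac1{1+t}-\frac34\cdot\frac2{1+2t}=\frac{t-1}{2(1+t)(1+2t)}>0.
\]

\smallskip\noindent\emph{The second fundamental form of $\Sigma$.}
The isometry with $d_3=-1$ and all other $d_i=1$ fixes $X$, and reverses both
$Y$ and the normal of $\Sigma$. So $\II_0(X,X)=\II_0(Y,Y)=0$ for $H_0$.
Invariance under $O(n-1)$ gives $\II_0(X,Y)=c_1r$ for a constant $c_1$.

Since $h$ vanishes over $\Sigma$, passing to $H_0+sh$ changes only the normal
derivative of the metric there. Hence
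\[
\II_s(X,X)=\II_s(Y,Y)=0,\qquad \II_s(X,Y)=c_1r+c_2s\,\Theta(p,u,q,v),
\]
for a constant $c_2\neq0$. By the Gauss equation,
\[
\curv_{H_0+sh}(X,Y)=\kappa r^2+\big(c_1r+c_2s\,\Theta(p,u,q,v)\big)^2.
\]
At $\Pi$ we have $r=0$ and $\Theta(p,u,q,v)=1$. The quadratic part is therefore
$\kappa r^2+(c_1r+c_2s)^2$, and this is positive definite in $(r,s)$.
\end{proof}

\section{Synergy}

Fix $t=2$ and $n\geq3$. Theorem \ref{hyper} leaves the planes of $Z_2$ on which
$T(\xi,\eta)=0$. We treat these with $\Psi$, whose effect on $Z_2$ has order
three.

\begin{lemma}\label{cubic}
For $\Pi\in Z_2$ there is a homogeneous cubic polynomial
$\Psi\mapsto F_\Psi(\Pi)$, depending continuously on $\Pi$, such that
\[
\sec_{H_\Psi}(\Pi)=F_\Psi(\Pi)+O(|\Psi|^4).
\]
Moreover, both the differential of $\sec_{H_\Psi}$ at $\Pi$ and
$\frac d{d\sigma}\big|_0\sec_{H_\Psi+\sigma h_T}(\Pi)$ are $O(|\Psi|^2)$.
\end{lemma}

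\begin{proof}
First let $\Psi=\varepsilon K\otimes K$ with $K\in\fg$. By Lemma
\ref{flats}(2), $\Pi$ is a plane of a flat contained in $\Sigma$. So the
curvature, its differential, and its first variation in the direction $h_T$ all
vanish at $\Pi$. The tensors $K\otimes K$ span the symmetric endomorphisms, so
these three quantities have no constant or linear Taylor terms in $\Psi$.

Along the same flat, each derivative of the momenta produces a factor
$\varepsilon$. By \eqref{L}, the derivative of $\sec_{H_\Psi}(\Pi)$ at
$\Psi=\varepsilon K\otimes K$, in any direction $\Phi$, is therefore
$O(\varepsilon^2)$. So the polarized quadratic Taylor term vanishes on every
pair $(K\otimes K,\Phi)$, and hence it vanishes identically.
\end{proof}

\begin{theorem}\label{reduction}
Suppose there are a symmetric endomorphism $\Psi$ of $\mathfrak{so}(n+1)$ and a
bilinear form $T$ such that $F_\Psi>0$ at every plane of $Z_2$ with
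$T(\xi,\eta)=0$. Then $S^n\times S^n$ admits a metric of positive sectional
curvature.
\end{theorem}

\begin{proof}
The hypothesis is an open condition on $\Psi$. After adding a small multiple of
some $K\otimes K$, we may assume that $[\Psi\zeta_0,\zeta_0]\neq0$. By
compactness there are $R,c>0$ such that
\[
F_\Psi+c_tR^2\,T(\xi,\eta)^2\geq c\quad\text{on }Z_2.
\]
Put
\[
H^\varepsilon=H_{\varepsilon\Psi}+\sigma h_T,\qquad\sigma=R\varepsilon^{3/2}.
\]

Use tubular coordinates $(\Pi,v)$ about $Z_2$, and let $r=|v|+\sigma$. Let
$q_\Pi$ be the quadratic polynomial of $H_0+\sigma h_T$, as in Section 2.
Expanding in $(v,\sigma)$ and using Lemma \ref{cubic}, we obtain
\[
\sec_{H^\varepsilon}(\Pi,v)=\varepsilon^3F_\Psi(\Pi)+q_\Pi(v,\sigma)
+O(\varepsilon^4+\varepsilon^2r+\varepsilon r^2+r^3).
\]
Let $v_0(\Pi)$ be the normal vector that minimizes $q_\Pi(\cdot,1)$, and put
$d=|v-\sigma v_0|$. By nondegeneracy and Theorem \ref{hyper}, there is a $c'>0$
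with
\[
q_\Pi(v,\sigma)\geq c'd^2+c_t\sigma^2T(\xi,\eta)^2.
\]
So the two main terms add up to at least $c\varepsilon^3+c'd^2$. Since
$r\leq d+O(\varepsilon^{3/2})$, the error is
$O\big((\varepsilon^{1/2}+d)(\varepsilon^3+d^2)\big)$. Thus $H^\varepsilon$ is
positively curved on a fixed neighborhood of $Z_2$ for all small
$\varepsilon>0$.

The set $Z_1$ is a flat locus of $H^\varepsilon$, because $h_T$ vanishes to
second order on the covectors of the first kind. By Lemma \ref{stable} and
compactness, $\sec_{H^\varepsilon}>0$ on all of $\mathcal G\setminus Z_1$.

Finally we apply Theorem \ref{drift} with $m_\varepsilon=\sigma h_T$ and
$h_\varepsilon=h_{H^\varepsilon}$. Its hypothesis at $\varepsilon=0$ is Theorem
\ref{twist}. For a fixed small $\varepsilon>0$ we obtain a form $k_\varepsilon$
with $Q(h_\varepsilon,k_\varepsilon)>0$ on $Z_1$. By Theorem \ref{criterion}(1)
and compactness, $H^\varepsilon+sh_\varepsilon+s^2k_\varepsilon$ has positive
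curvature for small $s>0$.
\end{proof}

It remains to find $\Psi$ and $T$. We regard a $4$--form as a symmetric
bilinear form on $\fg$ by
$\Theta(p\wedge x,q\wedge y)=\Theta(p,x,q,y)$.

Suppose that $\Psi_0\mu=\mu_\fk+\ip{\mu,K}K$ with $K\in\fk$. On $Z_2$ we have
$|\alpha\wedge\beta|^2=(1+t)^2$ for $H_0$, so \eqref{cheeger} gives
\begin{equation}\label{Fbound}
F_{\Psi_0}\geq\frac{|[\xi_\fk,\eta_\fk]|^2}{4(1+t)^2}\quad\text{on }Z_2.
\end{equation}
Write $\fg=\fk\oplus\fm$ orthogonally. Since $[\xi,\eta]=0$ and
$[\fk,\fm]\subset\fm$, we also have
\begin{equation}\label{km}
[\xi_\fk,\eta_\fk]=-[\xi_\fm,\eta_\fm]_\fk.
\end{equation}

\subsection{Positive Curvature on $S^6\times S^6$}

We use the following standard facts about the octonionic cross product on
$\mathbb R^7$ and its $3$--form $\varphi$; see \cite{HL}.
\begin{itemize}
\item We have $\mathfrak{so}(7)=\mathfrak g_2\oplus\fm$, where $\fm$ consists
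of the maps $A_z=z\times\cdot\,$. Both summands are absolutely irreducible
under $G_2$.
\item For a unit vector $z$, the map $A_z$ is an orthogonal complex structure
on $z^\perp$, and $v\times(z\times v)=z$ for unit $v\perp z$.
\item If a $3$--plane is closed under the cross product, then $*\varphi$
restricts to a volume form of unit length on its orthogonal complement.
\end{itemize}

Take $\fk=\mathfrak g_2$, $K=0$ and $T=*\varphi$. For a plane of $Z_2$, put
$z=p\times x$ and $z'=q\times y$. Since $|A_z|^2=3|z|^2$ and
$\ip{p\wedge x,A_v}=\ip{v,p\times x}$, we have
\[
\xi_\fm=\tfrac13A_z,\qquad\eta_\fm=\tfrac13A_{z'}.
\]
The map $z\wedge z'\mapsto[A_z,A_{z'}]_\fk$ is $G_2$--equivariant. It is not
zero, for otherwise $\fm$ would be an ideal of the simple Lie algebra
$\mathfrak{so}(7)$. By Schur's lemma it is a nonzero multiple of the projection
to $\fk$.

Suppose that $F_{\Psi_0}$ vanishes at our plane. By \eqref{Fbound} and
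\eqref{km}, $z\wedge z'\in\fm$. Nonzero elements of $\fm$ have rank $6$, so
$z'=\pm z$. Then $P$ and $P'$ are complex lines in $(z^\perp,A_z)$. The
orthogonal complement of $P\oplus P'$ in $\mathbb R^7$ is spanned by $z$ and a
third complex line, so it is closed under the cross product. Hence
$T(\xi,\eta)=\pm1$.

Thus $F_{\Psi_0}>0$ wherever $T(\xi,\eta)=0$, and Theorem \ref{reduction}
proves Theorem \ref{A} for $S^6\times S^6$.

\subsection{Positive Curvature on $S^5\times S^5$}

Here the subgroup and the bilinear form that we use leave a large family of
flats. On each of these flats one of the two circles is a complex line. This
produces a drift whose speed never vanishes, and we average along it.

Identify $\mathbb R^6$ with $\mathbb C^3$, with complex structure $J\in\fg$,
and regard elements of $\fg$ also as $2$--forms. Take
\[
\fk=\mathfrak u(3),\qquad K=\mathrm{diag}(i,2i,3i).
\]
Then $\fm$ consists of the real parts of the $(2,0)$--forms. It is the sum of
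three planes $\fm_{12},\fm_{13},\fm_{23}$, which $\ad_K$ rotates with speeds
$3,4,5$. Choose $\Lambda\in\fm$ with a nonzero component $\Lambda_{jl}$ in each
of these planes, and put
\[
T=J\wedge(J-\Lambda).
\]

\begin{lemma}\label{complex}
If $F_{\Psi_0}(\Pi)=0$ and $T(\xi,\eta)=0$, then $P$ or $P'$ is a complex line.
\end{lemma}

\begin{proof}
The symmetric space $SO(6)/U(3)=\mathbb CP^3$ has rank one. So by
\eqref{Fbound} and \eqref{km}, $\xi_\fm$ and $\eta_\fm$ are linearly dependent.
If $P$ is not complex, then
\[
\xi_\fm=\tfrac12(p\wedge x-Jp\wedge Jx)
\]
has the $4$--dimensional image $P+JP$. The same applies to $P'$. If neither
plane is complex, it follows that $P+JP=P'+JP'$, and so $P\oplus P'$ is a
complex $2$--plane. On it $J\wedge J$ is twice the volume form, and
$J\wedge\Lambda$ vanishes because it has type $(3,1)+(1,3)$. This gives
$T(\xi,\eta)=\pm2$, a contradiction.
\end{proof}

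Suppose that $P$ is complex and $P'\perp P$. Then $\xi\in\fk$,
$\ip{J,\xi}=\pm1$, and $|\ip{K,\xi}|\geq1$. Since $JP\perp P'$, every $B\in\fg$
satisfies
\begin{equation}\label{wedge}
(J\wedge B)(\xi,\eta)=\ip{J,\xi}\ip{B,\eta}+\ip{J,\eta}\ip{B,\xi}.
\end{equation}
In particular,
\begin{equation}\label{Tzero}
T(\xi,\eta)=0\quad\Longleftrightarrow\quad2\ip{J,\eta}=\ip{\Lambda,\eta}.
\end{equation}

For a quadratic form $\Phi$ on $\fg$, let $\partial_K\Phi$ be its derivative
along the periodic flow $\Ad_{\exp\tau K}$. The mean of $\ip{\Lambda,\cdot}^2$
under this flow is
\[
\mathcal M(B)=\tfrac12\sum_{j<l}|\Lambda_{jl}|^2|B_{jl}|^2,
\]
and this is positive definite on $\fm$. The form
$\mathcal M-\ip{\Lambda,\cdot}^2$ has mean zero. So there is a quadratic form
$\Phi_1$, depending only on the $\fm$--component, with
\[
\partial_K^2\Phi_1=\mathcal M-\ip{\Lambda,\cdot}^2.
\]
Choose $\Lambda'\in\fm$ with $\ad_K^2\Lambda'=\Lambda$, and put
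\[
\Phi_2(B,B')=\ip{J,B}\ip{\Lambda',B'}+\ip{J,B'}\ip{\Lambda',B}
-(J\wedge\Lambda')(B,B').
\]
We set $\Phi=\Phi_1+\Phi_2$, and view it also as a symmetric endomorphism.

\begin{proposition}\label{average}
If $\Pi\in Z_2$, $T(\xi,\eta)=0$, and $P$ or $P'$ is complex, then
\[
\frac d{d\lambda}\Big|_0F_{\Psi_0+\lambda\Phi}(\Pi)>0.
\]
\end{proposition}

\begin{proof}
By symmetry we may assume that $P$ is complex. Then $\xi_\fm=0$, so
\eqref{wedge} gives
\begin{equation}\label{null}
\Phi(\xi,\xi)=\Phi(\xi,\eta)=0.
\end{equation}
Also $[\xi_\fk,\eta_\fk]=0$ by \eqref{km}, so Lemma \ref{flats}(2) provides a
flat of $H_{\varepsilon\Psi_0}$ through $\Pi$. The map $u$ of that lemma is
unitary. Hence the first plane stays complex and \eqref{null} holds along the
whole flat.

Along the $\tau_1$--axis the momentum of $\beta$ is
$\Ad_{\exp(\varepsilon\tau_1\ip{\xi,K}K)}\eta$. So by \eqref{L}, the first
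variation of $H_{\varepsilon\Psi_0}$ in the direction $\ip{\Phi\mu,\mu}$ is
\[
\frac{\varepsilon^2\ip{\xi,K}^2\,(\partial_K^2\Phi)(\eta)}
{2|\alpha\wedge\beta|^2}.
\]
By Lemma \ref{cubic} this equals
$\varepsilon^2\frac d{d\lambda}\big|_0F_{\Psi_0+\lambda\Phi}(\Pi)
+O(\varepsilon^3)$. It therefore suffices to show that
$(\partial_K^2\Phi)(\eta)>0$.

On decomposable bivectors $\Phi_2(\eta)=2\ip{J,\eta}\ip{\Lambda',\eta}$, and
$J$ commutes with $K$. Using \eqref{Tzero}, we get
\[
(\partial_K^2\Phi)(\eta)
=\mathcal M(\eta)-\ip{\Lambda,\eta}^2+2\ip{J,\eta}\ip{\Lambda,\eta}
=\mathcal M(\eta).
\]
If $\mathcal M(\eta)=0$, then $\eta_\fm=0$ and $P'$ is complex. In that case
$\ip{J,\eta}=\pm1$ and $\ip{\Lambda,\eta}=0$, which contradicts \eqref{Tzero}.
\end{proof}

On the compact subset of $Z_2$ where $T(\xi,\eta)=0$, the function $F_{\Psi_0}$
is nonnegative by \eqref{Fbound}. By Lemma \ref{complex} and Proposition
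\ref{average}, its derivative in the direction $\Phi$ is positive at each of
its zeros. Hence $F_{\Psi_0+\lambda\Phi}>0$ on this set for small $\lambda>0$.
Theorem \ref{reduction} now gives positive curvature on $S^5\times S^5$, and
this completes the proof of Theorem \ref{A}.

\begin{remark}
For $n=3$ the hypothesis of Theorem \ref{reduction} holds trivially, with $T$
the volume form of $\mathbb R^4$. For $n=7$ it holds with
$\fk=\mathfrak{spin}(7)$ and $T$ the Cayley form, by the description of the
zero planes in \cite[Section 2.3]{LP}. So the same argument recovers the
existence theorems of \cite{GFL2} and \cite{LP}. Together with Theorems \ref{A}
and \ref{C}, it covers every $n$ with $2\leq n\leq7$ except $n=4$.
\end{remark}

\begin{thebibliography}{GFL3}

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic
Geometry}, Springer, 1998.

\bibitem[BDS]{BDS} J.-P. Bourguignon, A. Deschamps and P. Sentenac,
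\emph{Conjecture de H. Hopf sur les produits de vari\'et\'es}, Ann. Sci.
\'Ecole Norm. Sup. (4) \textbf{5} (1972), 277--302.

\bibitem[BH]{BH} S. Brendle and P. K. Hung, \emph{A metric on $S^2\times S^2$
with positive sectional curvature}, arXiv:2608.19068.

\bibitem[BQ]{BQ} D. Burago and H. Qiu, \emph{Rigidity and positive curvature
near product metrics on $S^2\times S^2$}, arXiv:2612.00394.

\bibitem[Ch]{Ch} J. Cheeger, \emph{Some examples of manifolds of nonnegative
curvature}, J. Differential Geom. \textbf{8} (1973), 623--628.

\bibitem[GFL1]{GFL1} S. Guo, E. X. Fang and J. Lu, \emph{A metric with positive
sectional curvature on $S^2\times S^3$}, arXiv:2608.22133.

\bibitem[GFL2]{GFL2} S. Guo, E. X. Fang and J. Lu, \emph{A metric with positive
sectional curvature on $S^3\times S^3$}, arXiv:2609.11980.

\bibitem[GFL3]{GFL3} S. Guo, E. X. Fang and J. Lu, \emph{A two-stage
construction of positive curvature on the Gromoll--Meyer sphere},
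arXiv:2609.12882.

\bibitem[HL]{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta
Math. \textbf{148} (1982), 47--157.

\bibitem[HT]{HT} J. Huizenga and K. Tapp, \emph{Invariant metrics with
nonnegative curvature on $SO(4)$ and other Lie groups}, Michigan Math. J.
\textbf{55} (2007), 609--630.

\bibitem[LP]{LP} X. Li and P. Petersen, \emph{Positive sectional curvature on
$S^7\times S^7$ and Riemannian submersions onto a factor}, arXiv:2612.08416.

\bibitem[Ot]{Ot} S. S. Ottenburger, \emph{Geometric deformations and topology
in positive sectional curvature}, arXiv:2612.13073.

\bibitem[Ou]{Ou} Z. Ouyang, \emph{A positively curved metric on the
Gromoll--Meyer sphere}, arXiv:2609.11484.

\bibitem[PW]{PW} P. Petersen and F. Wilhelm, \emph{Some principles for
deforming nonnegative curvature}, arXiv:0908.3026.

\bibitem[St]{St} M. Strake, \emph{Curvature increasing metric variations},
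Math. Ann. \textbf{276} (1987), 633--641.

\bibitem[SV]{SV} \emph{Positively curved metrics on $S^2\times S^2$ via 2nd
variation}, arXiv:2612.15031.

\bibitem[Wi]{Wi} B. Wilking, \emph{Manifolds with positive sectional curvature
almost everywhere}, Invent. Math. \textbf{148} (2002), 117--141.

\end{thebibliography}

\end{document}
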